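\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\dd}{\sqrt{-1}\,\partial\bar{\partial}}
\newcommand{\ddp}{\sqrt{-1}\,\partial_+\bar{\partial}_+}
\newcommand{\ddm}{\sqrt{-1}\,\partial_-\bar{\partial}_-}
\newcommand{\heat}{\left(\partial_t-\mathcal L\right)}
\newcommand{\gw}{\omega}
\newcommand{\hw}{\hat{\omega}}
\newcommand{\hg}{\hat{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\N}{\nabla}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\VV}{\mathcal V}
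\newcommand{\EE}{\mathcal E}
\newcommand{\C}{\mathbb C}
\newcommand{\IP}[1]{\left<#1\right>}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title{The Calabi conjecture for the twisted Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the complex twisted Monge-Amp\`ere equation, with arbitrary smooth right
hand side, on every compact generalized K\"ahler manifold with commuting complex
structures.  This proves the analogue of the Calabi conjecture proposed by Streets.
The associated parabolic equation converges exponentially to the solution from any
initial metric.  The estimates rest on an extension theorem for the local product
structure, and on a barrier built from Legendre transforms of leafwise envelopes.
\end{abstract}

\maketitle

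\section{Introduction}
\subsection{Statement of Main Theorem}

Let $(M^{2n},\hg,J_A,J_B)$ be a compact connected generalized K\"ahler manifold with
$[J_A,J_B]=0$.  The tangent bundle of $(M,J_A)$ is then the orthogonal sum of two
holomorphic foliations $T_+$ and $T_-$, of ranks $k$ and $l$.  For
$u\in C^\infty(M)$ put
\begin{align*}
\square u=\ddp u-\ddm u,\qquad \gw^u=\hw+\square u,
\end{align*}
where $\del_\pm$ differentiates along $T_\pm$.  We call $u$ \emph{admissible} if
$\gw^u>0$.  In that case $\gw^u$ defines a generalized K\"ahler metric
$g^u=g^u_+\oplus g^u_-$.  Given $F\in C^\infty(M)$, the \emph{complex twisted
Monge-Amp\`ere equation} asks for an admissible $u$ and a constant $c$ with
\begin{align}\label{elliptic}
\log\frac{\det g^u_+}{\det\hg_+}-\log\frac{\det g^u_-}{\det\hg_-}=F+c.
\end{align}
Its parabolic version is
\begin{align}\label{parabolic}
\del_t u=\log\frac{\det g^u_+}{\det\hg_+}-\log\frac{\det g^u_-}{\det\hg_-}-F,
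\qquad u(\cdot,0)=0.
\end{align}
When $k=0$ or $l=0$ these are the equations solved by Yau \cite{Yau} and Cao
\cite{Cao}, so we assume $k,l\geq1$.  The operator is then neither convex nor
concave.

Streets \cite[\S3]{S1} proposed the solvability of (\ref{elliptic}) as the analogue
of the Calabi conjecture in this geometry.  Streets and Warren \cite{SW} proved the
Evans-Krylov estimate for the twisted operator, which gives higher regularity once
the complex Hessian is bounded and the equation is uniformly elliptic.  We prove the
remaining a priori estimates, with no further hypothesis.

\begin{thm}\label{main}
Let $(M^{2n},\hg,J_A,J_B)$ be a compact connected generalized K\"ahler manifold with
$[J_A,J_B]=0$, and let $F\in C^\infty(M)$.
\begin{itemize}
\item Equation (\ref{elliptic}) has a smooth admissible solution $(u,c)$.  The
constant $c$ is unique, and $u$ is unique up to adding a constant.
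\item Equation (\ref{parabolic}) has a smooth admissible solution on $[0,\infty)$,
and $u-ct$ converges exponentially in $C^\infty$ to a solution of (\ref{elliptic}).
\end{itemize}
\end{thm}

For surfaces, where $k=l=1$, the elliptic problem was solved by Fang and Jordan
\cite{FJ}; see \cite{Jordan} for a related flow.  In higher dimensions the existence
results that we know concern the particular $F$ for which (\ref{parabolic}) is the
pluriclosed flow, on manifolds where the limit is K\"ahler Ricci-flat or Bismut-flat.
They are due to Streets \cite{S2} when $l=1$ and certain cohomology classes vanish, to
Garcia-Fernandez, Jordan and Streets \cite{GJS} on Bismut-flat backgrounds, and to
Apostolov, Fu, Streets and Ustinovskiy \cite{AFSU} on K\"ahler manifolds with $c_1=0$.
For general $F$, Theorem \ref{main} appears to be new even on a product of two
K\"ahler manifolds.

The main difficulty is visible in the linearized operator $\LL$.  Writing $g=g^u$,
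\begin{align*}
\LL u=k-l-\tr_{g_+}\hg_++\tr_{g_-}\hg_-.
\end{align*}
The two traces have opposite signs, so no multiple of $u$ can absorb the curvature
terms in Yau's second order estimate.  We need instead a function which behaves like
$u$ along one foliation and is nearly constant along the other.  To find it we take
plurisubharmonic envelopes on the leaves of $T_+$, depending on a parameter, and form
their Legendre transforms in that parameter.  The pluriclosed condition makes these
transforms nonnegative supersolutions along $T_-$.  Their logarithms therefore have
controlled energy, and averaging over many scales makes the derivative along $T_-$ as
small as we please in an integral sense.  This is enough for $L^p$ estimates, and
these imply pointwise ones.

The envelopes have to be formed in product charts of very large size, while the
universal cover of $M$ need not be a product.  The second ingredient, Theorem
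\ref{charts}, says that the local product structure always extends outside a
pluripolar set.  It also yields the $C^0$ estimate.

\subsection{Consequences for pluriclosed flow}

The pluriclosed flow of Streets and Tian \cite{ST} is $\del_t\gw=-\rho_B^{1,1}$, where
$\rho_B$ is the Ricci form of the Bismut connection.  For the metrics considered here
it is shown in \cite[\S3]{S1} that, in coordinates adapted to the splitting,
\begin{align}\label{transgression}
\rho_B^{1,1}(g)=-\square\log\frac{\det g_+}{\det g_-}.
\end{align}
The class $\chi=\chi(J_A,J_B)$ of this form modulo the image of $\square$ does not
depend on $g$, and plays the role of the first Chern class.

\begin{thm}\label{geometric}
Let $(M^{2n},\hg,J_A,J_B)$ be as in Theorem \ref{main}.
\begin{itemize}
\item Every representative of $\chi$ equals $\rho_B^{1,1}(g)$ for exactly one metric of
the form $g=g^u$.
\item If $\chi=0$, the pluriclosed flow starting at $\hg$ exists for all time and
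converges exponentially in $C^\infty$ to the unique metric $g^u$ with
$\rho_B^{1,1}=0$.
\end{itemize}
\end{thm}

Here $M$ need not admit a K\"ahler metric, and no fixed point of the flow is assumed
to exist.  For general pluriclosed initial data on K\"ahler manifolds, maximal
existence, and convergence when $c_1=0$, were recently proved by Streets \cite{S3}.
His argument also passes through $L^p$ bounds for the metric, which he obtains by
different means.

\subsection{Outline}

Section \ref{chartsec} constructs the large product charts.  Section \ref{evolsec}
lists the differential inequalities satisfied along (\ref{parabolic}); their
derivations are in the appendix, \S\ref{calcsec}.  Section \ref{estsec} contains the
oscillation estimate, the barrier and the second order estimate.  Theorems \ref{main}
and \ref{geometric} are proved in \S\ref{proofsec}.

\section{Product Charts}\label{chartsec}
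\subsection{Background on Commuting Generalized K\"ahler Manifolds}

By Apostolov and Gualtieri \cite{AG} (see \cite[\S2]{S1}), $M$ is covered by
\emph{adapted} holomorphic coordinates $(z,w)\in\C^k\times\C^l$, in which $T_+$ is
spanned by the $\del_{z_i}$ and $T_-$ by the $\del_{w_p}$.  Each of the metrics
$g=g^u$, including $\hg$, is K\"ahler on the leaves of both foliations and satisfies
\begin{align}\label{pc}
\del_{w_p}\del_{\bar w_q}(g_+)_{i\bar j}+\del_{z_i}\del_{\bar z_j}(g_-)_{p\bar q}=0.
\end{align}
These are the only properties of generalized K\"ahler metrics used in the proof of
Theorem \ref{main}.  Everything is symmetric under exchanging $T_+$ with $T_-$ and
$(u,F)$ with $(-u,-F)$.

\begin{defn}
A \emph{product chart} is a local biholomorphism $f:\Omega_+\times\Omega_-\to M$ which
carries the tangent bundles of the complex manifolds $\Omega_\pm$ to $T_\pm$.  It need
not be injective.
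\end{defn}

In this section all lengths and areas refer to $\hg$.  The leaves and their covering
spaces are complete and have uniformly bounded geometry.  They therefore carry
distance-like functions with uniformly bounded gradient and Hessian, which gives the
following.

\smallskip
\noindent\textbf{(C)} \emph{Given $R_0,\ep>0$ there is $R$ such that every pointed
covering space of a leaf carries a smooth function $0\leq\zeta\leq1$, equal to $1$ on
the ball of radius $R_0$, compactly supported in the ball of radius $R$, with
$-\ep\hw\leq\dd\zeta\leq\ep\hw$.}
\smallskip

Fix $o\in M$, and let $(X,x_0)$ and $(Y,y_0)$ be the universal covers of the leaves of
$T_+$ and $T_-$ through $o$.  Holonomy defines a product chart germ $f$ along
$(X\times\{y_0\})\cup(\{x_0\}\times Y)$, which restricts to the two covering maps.  Our
aim is to continue $f$ analytically.

For $w\in Y$, take the germ at $w$ of the map $Y\to M$ and transport it by holonomy
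along all paths tangent to $T_+$.  The set $L_w$ of germs so obtained is a pointed
covering space of the $T_+$ leaf through the image of $w$.  Let $L_w(R)$ be the open
ball of radius $R$ about its base point.  A path of length at most $R$ is covered by a
bounded chain of adapted charts from a fixed finite atlas.  This gives the following.

\smallskip
\noindent\textbf{(H)} \emph{Given $R$ there are $r,C_R>0$, independent of $w$, such
that the germs in $L_w(R)$ extend to the ball $B_r(w)\subset Y$ and form a product
chart on $L_w(R)\times B_r(w)$.  In this chart the metrics on the slices over $w'$ and
$w''$ agree up to the factor $e^{C_Rd(w',w'')}\leq2$.  In particular, taking germs at
$w'$ maps $L_w(R)$ into $L_{w'}(2R)$.}

\subsection{Continuation along Discs}

Let $D_s\subset\C$ be the disc of radius $s$, and $D=D_1$.  By a \emph{disc in $X$} we
mean a holomorphic map $\gamma$ from a neighborhood of $\overline D$ to $X$ with
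$\gamma(0)=x_0$.  We say $\gamma$ is \emph{regular at} $w\in Y$ if the germ of $f$ at
$(x_0,w)$ continues analytically, through germs of product charts, along
$\lambda\mapsto(\gamma(\lambda),w)$, $\lambda\in\overline D$.  This is an open condition
on $(\gamma,w)$.  For a function $\tau$ with values in $[0,\infty]$, the notation
$\dd\tau\leq C\hw$ will mean that $-\tau$ is $C\hw$-plurisubharmonic; in particular
$\tau$ is lower semicontinuous.

\begin{lemma}\label{disclemma}
Let $\gamma$ be a disc in $X$, and $Y'\Subset Y$ a domain containing $y_0$.  There is a
function $\tau_\gamma:Y'\to[0,\infty]$, finite at $y_0$, with
$\dd\tau_\gamma\leq C\hw$ for some $C$, and with the following properties.
\begin{enumerate}
\item[(a)] If $\tau_\gamma(w)<\infty$, then $\lambda\mapsto\gamma(s\lambda)$ is regular
at $w$ for every $s\in(0,1)$.
\item[(b)] Let $E\subset D\setminus\{0\}$ be polar and closed in $D$.  If $f$ has a
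single-valued continuation along $\lambda\mapsto(\gamma(\lambda),w)$,
$\lambda\in D\setminus E$, and the resulting curve in $M$ has finite area, then
$\tau_\gamma(w)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta<\frac12$ so that $f_\gamma(\lambda,w):=f(\gamma(\lambda),w)$ is defined
near $\overline D_{2\delta}\times\overline{Y'}$.  For $w\in Y'$ let $\Sigma_w$ be the
set of all germs obtained by continuing the germ of $f_\gamma$ at $(0,w)$ along paths
in $D\times\{w\}$.  This is a connected Riemann surface, spread without branching over
$D$ and containing a distinguished copy of $D_{2\delta}$.  We give it the flat metric
of $D$.  Restricting germs to $\{\lambda\}\times Y$ defines a holomorphic map
$h_w:\Sigma_w\to L_w$.  Write $h_w^*\hw=e_w\,dA$, and let $\Sigma_w(R)$ be the
component of $h_w^{-1}(L_w(R))$ containing $0$.  By (H) there are maps over $D$
\begin{align}\label{transport}
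\Sigma_w(R)\hookrightarrow\Sigma_{w'}(2R),\qquad d(w,w')<r(R),
\end{align}
and they are injective by the identity theorem.

\smallskip
\emph{Step 1: definition of $\tau_\gamma$.}  Put
$\|\vp\|^2=\int(|\N\vp|^2+\vp^2)\,dA$.  Let $\kappa$ be the minimum of $\|\vp\|^2$ over
functions in $H^1_0(D)$ equal to $1$ on $D_\delta$, and let $\vp_0$ be the minimizer.
It is continuous and positive in $D$.  A \emph{competitor at $w$} is a compactly
supported $\vp\in H^1(\Sigma_w)$ with $\vp\geq0$ and $\vp=1$ on $D_\delta$.  Its maximum
$\bar\vp$ over the fibers of $\Sigma_w\to D$ is locally a maximum of finitely many
$H^1$ functions.  Passing from $\vp$ to $\bar\vp$ increases neither term of the norm,
so $\|\vp\|^2\geq\|\bar\vp\|^2\geq\kappa$.  For $N\geq1$ set
\begin{align*}
J_N(\vp,w)=N\left(\|\vp\|^2-\kappa\right)+\int\vp\,e_w\,dA,\qquad
\tau_N(w)=\inf_\vp J_N(\vp,w).
\end{align*}
The $\tau_N$ are nonnegative and increase with $N$.  Let $\tau_\gamma$ be their limit.

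In the situation of (b) we may assume that $E$ misses $D_{2\delta}$, and then
$D\setminus E\subset\Sigma_w$.  As $E$ is polar, $\vp_0$ is an $H^1$ limit of
competitors $\vp\leq\vp_0$ supported in $D\setminus E$.  Hence
$\tau_\gamma(w)\leq\int\vp_0e_w\,dA<\infty$.  This proves (b), and also that
$\tau_\gamma(y_0)<\infty$.

\smallskip
\emph{Step 2: the Hessian bound.}  Fix $N$.  In computing $\tau_N(w)$ it suffices to use
the minimizers of $J_N(\cdot,w)$ among competitors in $H^1_0(\Sigma')$, where $\Sigma'$
runs over the relatively compact domains of $\Sigma_w$ containing $\overline D_\delta$.
Let $\vp$ be such a minimizer, extended by zero.  Truncation shows $\vp\leq1$.  If
$\psi\geq0$ is a test function on $\Sigma_w\setminus\overline D_\delta$, comparison with
$(\vp-t\psi)^+$ gives $\int|\N\vp|^2\leq\int|\N(\vp-t\psi)|^2$ for $t>0$.  Thus $\vp$ is
subharmonic on $\Sigma_w\setminus\overline D_\delta$.

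By (C) there is a cutoff $\zeta$ on $L_w$, equal to $1$ on $h_w(D_{2\delta})$ and
supported in $L_w(R)$, such that $2N\Delta(\zeta\circ h_w)\leq e_w$.  Here $R$ depends
on $N$ but not on $w\in Y'$.  For $m=(\vp-\zeta\circ h_w)^+$ we find
\begin{align*}
0\geq J_N(\vp,w)-J_N(\vp-m,w)\geq
N\int|\N m|^2\,dA+\int m\left(e_w-2N\Delta(\zeta\circ h_w)\right)dA.
\end{align*}
Hence $m=0$.  By minimality $\vp$ also vanishes on the components of
$h_w^{-1}(L_w(R))$ not containing $0$, so it has compact support in $\Sigma_w(R)$.

By (\ref{transport}), $\vp$ is therefore a competitor at every $w'\in B_r(w)\cap Y'$,
with $r$ independent of $w$ and $\Sigma'$.  Let $\xi$ be a unit $(1,0)$ vector at $w'$,
and let $q=(f_\gamma^*\hg_-)(\xi,\bar\xi)$, a nonnegative function on $\Sigma_w(R)$.
Fix a cutoff $0\leq\eta\leq1$ supported in $D_{2\delta}$ and equal to $1$ near
$\overline D_\delta$.  By (\ref{pc}),
\begin{align*}
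2\,\del_\xi\del_{\bar\xi}J_N(\vp,\cdot)=-\int\vp\,\Delta q\,dA
=-\int\vp\,\Delta\big((1-\eta)q\big)\,dA-\int\vp\,\Delta(\eta q)\,dA\leq C.
\end{align*}
Indeed the first term is nonpositive by subharmonicity.  The second involves only
$0\leq\vp\leq1$ and the map $f_\gamma$ on $\overline D_{2\delta}\times\overline{Y'}$, so
$C$ is independent of $N$.  On any ball of radius $r/2$ in $Y'$, the function $\tau_N$
is the infimum of the functions $J_N(\vp,\cdot)$ arising from points of that ball.  By
(H) their logarithms are uniformly Lipschitz.  So $\tau_N$ is continuous and
$\dd\tau_N\leq C\hw$.  The same bound holds for the increasing limit $\tau_\gamma$.  In
particular $Y_0=\{\tau_\gamma<\infty\}$ has pluripolar complement in $Y'$, and is dense
and connected.

\smallskip
\emph{Step 3: if $w\in Y_0$, then $\Sigma_w=D\setminus E_w$ with $E_w$ polar.}  Choose
competitors with $J_N(\vp_N,w)\leq\tau_\gamma(w)+1$.  Then $\|\vp_N\|^2\to\kappa$.  By
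the parallelogram law $\bar\vp_N\to\vp_0$ in $H^1_0(D)$, and $\vp_N$ converges in
$H^1(\Sigma_w)$ to some $\vp_\infty\geq0$.  This limit minimizes the norm, so it solves
$\Delta\vp_\infty=\vp_\infty$ off $\overline D_\delta$ and is positive everywhere.  Also
$\int\vp_N^2\,dA-\int\bar\vp_N^2\,dA\to0$, which is impossible if two sheets of
$\Sigma_w$ lie over the same open set.  So $\Sigma_w=D\setminus E_w$ for a closed set
$E_w$.  The positive function $\vp_0$ lies in $H_0^1(D\setminus E_w)$, hence $E_w$ is
polar.  By Fatou's lemma, $\int\vp_0e_w\,dA<\infty$.

\smallskip
\emph{Step 4: $E_w$ is empty for $w\in Y_0$.}  For almost every $s<1$ the circle
$\del D_s$ misses $E_w$.  The curve $h=h_w:\overline D_s\setminus E_w\to L_w$ has finite
area, and we claim that its image is bounded.  Take a point of the image at distance
more than $1$ from $h(\del D_s)$.  Choose holomorphic coordinates $x$ of uniform size
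centered there, and a cutoff $\zeta$ in these coordinates, equal to $1$ near $0$ and
supported in the unit ball about the point.  Then for $\ep>0$
\begin{align*}
\int_{D_s\setminus E_w}\dd\,h^*\big(\zeta\log(|x|^2+\ep)\big)=0.
\end{align*}
Stokes' theorem applies because the function has finite Dirichlet integral and
integrable Laplacian, and a compact polar set admits cutoffs with arbitrarily small
Dirichlet integral.  Where $\zeta=1$ the integrand is nonnegative, and as $\ep\to0$ it
contributes at least $2\pi$ near a zero of $x\circ h$.  Elsewhere it is bounded by
$Ce_w\,dA$.  So the curve has a definite amount of area in that unit ball.  Since its
image is connected, the claim follows.

Thus $\overline D_s\setminus E_w\subset\Sigma_w(R)$ for some $R$.  If $w'\in Y_0$ is
close to $w$, (\ref{transport}) gives
$\overline D_s\setminus E_w\subset\Sigma_{w'}(2R)$.  By density
$\overline D_s\setminus E_{w'}\subset\Sigma_{w'}(3R)$, and we may apply
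(\ref{transport}) in the other direction.  Hence
$E_{w'}\cap\overline D_s=E_w\cap\overline D_s$.  It follows that for each $\lambda\in D$
the condition $\lambda\in E_w$ is locally constant on $Y_0$.  As $Y_0$ is connected and
$E_{y_0}$ is empty, every $E_w$ is empty.

\smallskip
\emph{Step 5: proof of (a).}  Fix $s<1$.  The set $O$ of $w'\in Y'$ for which $f_\gamma$
continues along $\overline D_s\times\{w'\}$ is open and contains $Y_0$, so it is
connected.  Join $y_0$ to $w\in Y_0$ by a path $c$ in $O$.  The paths
$f_\gamma(\lambda,c(\cdot))$ are tangent to $T_-$ and depend continuously on
$\lambda\in\overline D_s$.  Transport along them the germs of $X\to M$ at
$\gamma(\lambda)$.  Together with the germs $f_\gamma(\lambda,\cdot)$ at $w$, the results
determine product chart germs at $(\gamma(\lambda),w)$, and these continue $f$.
\end{proof}

\subsection{Large Product Charts}

\begin{thm}\label{charts}
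Let $X'\Subset X$ and $Y'\Subset Y$ be domains containing the base points.  There are a
function $\tau:Y'\to[0,\infty]$ with $\tau(y_0)\leq1$ and $\dd\tau\leq\hw$, and a domain
$O$ with $\{\tau<\infty\}\subset O\subset Y'$, such that $f$ extends to a product chart
on $X'\times O$.  In particular $Y'\setminus O$ is pluripolar.
\end{thm}

\begin{proof}
By a theorem of Forn\ae ss and Stout \cite{FS}, every connected complex manifold is the
image of the unit ball under a local biholomorphism.  Choose such a map
$\pi:\mathbb B\to X$ with $\pi(0)=x_0$, and put $\gamma_z(\lambda)=\pi(\lambda z)$.  Take
a dense sequence $z^j$ in $\mathbb B$ and let $\tau=\sum_jc_j\tau_{\gamma_{z^j}}$, with
$c_j>0$ so small that the two stated bounds hold.

Suppose $\tau(w)<\infty$.  By Lemma \ref{disclemma}(a), the open set
$\mathcal R=\{z\in\mathbb B:\gamma_z\text{ is regular at }w\}$ is dense.  We claim that
$\mathcal R=\mathbb B$.

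Choose a disc $\gamma'$ in $Y$ passing through $w$, and let $Z\subset X$ be the closed
set of points at which $\gamma'$ is not regular.  Continuation along $\gamma'$ extends
the germ of $f$ at $(x_0,w)$ to a neighborhood of $(X\setminus Z)\times\{w\}$.  Apply
Lemma \ref{disclemma}, with the foliations exchanged, to a slight enlargement of
$\gamma'$.  It shows that in any relatively compact domain containing $x_0$, the set $Z$
lies in the polar locus of a quasi-plurisubharmonic function finite at $x_0$.  So
$\gamma_z^{-1}(Z)$ is polar for every $z$.  For $z\in\mathcal R$, the two continuations
of $f$ agree on the connected set $\overline D\setminus\gamma_z^{-1}(Z)$.

Fix $z_*\in\mathbb B$.  After replacing $z_*$ by a slightly larger multiple, we may
assume that $\gamma_z(\del D)$ misses $Z$ for all $z$ in a closed ball $K$ about $z_*$.
For $z\in K\cap\mathcal R$ the curves $f(\gamma_z(\cdot),w)$ lie in a single leaf, on
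which $\hw$ is closed.  The derivative of their area with respect to $z$ is thus an
integral over $\del D$, and is bounded on $K\cap\mathcal R$.  Move along a segment from
a point of $K\cap\mathcal R$ to $z_*$, and suppose there is a first point
$z'\notin\mathcal R$.  By Fatou's lemma $f(\gamma_{z'}(\cdot),w)$ has finite area on
$\overline D\setminus\gamma_{z'}^{-1}(Z)$, and it is holomorphic near $\del D$.  Parts
(b) and (a) of Lemma \ref{disclemma}, applied to $\gamma_{(1+\ep)z'}$, give
$z'\in\mathcal R$.  This contradiction proves the claim.

Now choose $r<1$ with $X'\subset\pi(\{|z|<r\})$.  Let $O$ be the set of $w\in Y'$ at
which all $\gamma_z$ with $|z|\leq r$ are regular.  It is open and contains
$\{\tau<\infty\}$, so it is connected.  Continuation along the $\gamma_z$ gives a product
chart $\tilde f$ on $\{|z|<r\}\times O$.  If $\pi(z)=\pi(z')$, then
$\tilde f(z,\cdot)=\tilde f(z',\cdot)$ near $y_0$, and hence on $O$.  So $\tilde f$
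descends to $X'\times O$.
\end{proof}

\begin{rmk}
The exceptional set is necessary, as the chart $(z,w)$ on a diagonal Hopf surface shows.
Pluripolar singular sets of this kind occur in Ivashkovich's Hartogs theorem for maps
into pluriclosed manifolds \cite{Iv}.  For compact K\"ahler manifolds, the splitting of
the universal cover conjectured by Beauville \cite{Beauville} is proved in the preprint
\cite{OA}.  We use neither result.  The obstacle problem in Lemma \ref{disclemma} was
suggested by the Hele-Shaw flow, as in \cite{RWN}.
\end{rmk}

\begin{cor}\label{cutoffs}
Given $o\in M$ and $\ep>0$, there are open sets $x_0\in\Omega_+\Subset X$ and
$y_0\in\Omega_-\Subset Y$ such that $f$ is a product chart near
$\overline\Omega_+\times\overline\Omega_-$, and functions
$\rho_\pm\in C^\infty(\Omega_\pm)$ such that $\rho_\pm\leq1$, $\rho_\pm\leq0$ outside a
compact set, $\rho_\pm\geq\frac34$ at the base point, and $\dd\rho_\pm\geq-\ep\hw$.
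\end{cor}

\begin{proof}
We may assume $\ep<\frac18$.  Use (C), with $\ep/3$ in place of $\ep$, to choose cutoffs
$\zeta_+$ on $X$ and $\zeta_-$ on $Y$.  Apply Theorem \ref{charts} with domains
$X',Y'$ containing their supports.  Take $\rho_+=\zeta_+$ and
$\supp\zeta_+\subset\Omega_+\Subset X'$.  The bounded function
$\rho=\max(\zeta_--\frac\ep3\tau,0)$ is $\frac{2\ep}3\hw$-plurisubharmonic.  It vanishes
outside the compact set $\supp\zeta_-\cap\{\tau\leq3/\ep\}\subset O$.  Choose
$\Omega_-\Subset O$ containing this set.  On relatively compact sets, a bounded
quasi-plurisubharmonic function is a decreasing limit of smooth ones, with arbitrarily
small loss of positivity \cite[Theorem 2]{BK}.  If $\rho_j$ are such approximations of
$\rho$, then by Dini's lemma $\rho_-=\rho_j-\frac18$ has the required properties for
large $j$.
\end{proof}

\section{Evolution Equations}\label{evolsec}

Equation (\ref{parabolic}) is strictly parabolic, so it has an admissible solution on a
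maximal interval $[0,T)$.  Write $g=g^u$.  From now on $C$ and $c$ denote positive
constants depending only on the background data and $F$, and not on $t$ or $T$.
Further dependence is shown by subscripts.  The linearized operator is
\begin{align*}
\LL=\Delta_++\Delta_-,\qquad\Delta_+=g_+^{i\bar j}\del_{z_i}\del_{\bar z_j},\qquad
\Delta_-=g_-^{p\bar q}\del_{w_p}\del_{\bar w_q}.
\end{align*}
We write $\N=\del$ and $\N_\pm=\del_\pm$ on functions.  Norms and real inner products of
$(1,0)$-forms are taken with respect to $g$ unless indicated, so that
$\LL v^2=2v\LL v+2|\N v|^2$.  Differentiating (\ref{parabolic}) in time and using the
maximum principle gives
\begin{align}\label{udot}
\heat\dot u=0,\qquad|\dot u|\leq\sup|F|.
\end{align}
Define
\begin{gather*}
\phi_\pm=\log\frac{\det g_\pm}{\det\hg_\pm},\qquad V=\tr_g\hg,\qquad
\VV=V+|\N\dot u|^2,\\
P=1+|\del u|_{\hg}^2,\qquad S=2n+\hg^{a\bar b}g^{c\bar d}u_{a\bar d}u_{c\bar b}.
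\end{gather*}
Expanding the last expression in blocks,
\begin{align}\label{Sblocks}
S=\tr_{\hg}g+\tr_g\hg
+\left(\hg_+^{i\bar j}g_-^{p\bar q}+g_+^{i\bar j}\hg_-^{p\bar q}\right)
u_{z_i\bar w_q}u_{w_p\bar z_j}.
\end{align}
So a bound for $S$ controls $g$, $g^{-1}$ and the full complex Hessian of $u$.

\begin{prop}\label{evol}
Along (\ref{parabolic}) we have
\begin{align}
\heat(-\phi_+)&\leq-c|\N\phi_+|^2+C\VV,\label{phiev}\\
\heat S&\leq-S^{-1}|\N S|^2+CVS.\label{Sev}
\end{align}
Moreover, for $N\geq1$ let $G=S+NP$ and $\theta=NP/G$.  Then, with $C$ independent of
$N$,
\begin{align}\label{Gev}
\heat\log G\leq C(1+V)-\tfrac N2(1-\theta)+2\sqrt{N\theta}\,|\N\log G|.
\end{align}
\end{prop}

\begin{proof}
See \S\ref{calcsec}.
\end{proof}

Let $d\mu_0$ be the volume form of $\hg$, and put $d\mu=e^{\phi_+}d\mu_0$.  In adapted
coordinates the density of $\mu$ is a constant multiple of
\begin{align*}
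\det g_+\det\hg_-=e^{\dot u+F}\det g_-\det\hg_+.
\end{align*}
Since $g$ is K\"ahler on the leaves, $\Delta_\pm$ is symmetric with respect to the
density $\det g_\pm$.  Therefore
\begin{align}\label{ibp}
\int\psi\,\Delta_\pm v\,d\mu=-\int\IP{\N_\pm v,\N\psi+\psi\,\Gamma}d\mu,\qquad
|\Gamma|^2\leq C\VV,
\end{align}
where $\Gamma=\del_+\log\det\hg_-+\del_-(\log\det\hg_++\dot u+F)$.  For
$v,\psi\in W^{1,2}$ we take (\ref{ibp}) as the definition of its left side.  Finally, for
$h\in W^{1,2}\cap L^\infty(M)$ put
\begin{align*}
\|h\|^2=\int_Mh^2\,d\mu,\qquad\DD(h)=\int_M\left(|\N h|^2+\VV h^2\right)d\mu.
\end{align*}

\section{A Priori Estimates}\label{estsec}
\subsection{Oscillation Estimate}

The first part of the next proof adapts B\l ocki's proof of the $C^0$ estimate in the
K\"ahler case \cite{Bl1}.  Theorem \ref{charts} takes the place of the $L^1$ bound for
K\"ahler potentials.

\begin{prop}\label{C0}
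For all $t<T$ we have $\osc_Mu(\cdot,t)\leq C$.
\end{prop}

\begin{proof}
By (\ref{udot}), $|\phi_+-\phi_-|\leq C$.  Fix $t$, take adapted coordinates on a unit
ball centered at a minimum point of $u$, and let $v=u+\ep(|z|^2+|w|^2)$ for a small fixed
$\ep$.  Let $\mathcal C$ be the set where $v$ has a supporting plane from below of slope
less than $\ep/2$.  The gradient of $v$ maps $\mathcal C$ onto the ball of radius
$\ep/2$, so $\int_{\mathcal C}\det D^2v\geq c$.  On $\mathcal C$ we have $u\leq\inf u+1$
and $D^2v\geq0$, and hence $g_+\geq\frac12\hg_+$ and $g_-\leq2\hg_-$.  It follows that
$\phi_+\leq C$ there, and then $g_+\leq C\hg_+$.  Since also $g_->0$, the trace of the
nonnegative matrix $D^2v$ is bounded on $\mathcal C$.  So $\mathcal C$ has a definite
measure.  Together with the symmetric argument this gives
\begin{align}\label{abp}
\mu_0\{u\leq\inf u+1\}\geq c,\qquad\mu_0\{u\geq\sup u-1\}\geq c.
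\end{align}

Suppose $\osc u_j\to\infty$, where $u_j=u(\cdot,t_j)$, and put
$v_j=(u_j-\inf u_j)/\osc u_j$.  These functions are bounded, and each of their two
partial Laplacians is bounded on one side.  Their Laplacians are therefore locally
bounded in $L^1$, and a subsequence converges in $L^1$.  The limit $v_\infty$ satisfies
$0\leq v_\infty\leq1$ and $\ddp v_\infty\geq0\geq\ddm v_\infty$.  By (\ref{abp}) the sets
$A_0=\{v_\infty=0\}$ and $A_1=\{v_\infty=1\}$ have positive measure.

Consider a product chart with connected factors.  By the strong maximum principle on
almost every slice, the preimages of $A_1$ and $A_0$ have the forms $\Omega_+\times A_1'$
and $A_0'\times\Omega_-$, up to null sets.  They are disjoint, so one of them is null.
Let $\mathcal O$ be the union of the images of all such charts in which $A_1$ is not
null.  Then $\mathcal O$ is open and nonempty, and $A_0\cap\mathcal O$ is null.

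Let $U$ be a small adapted polydisc containing a point $o\in\mathcal O$.  By the product
form of $A_1$, the $T_-$ leaf through $o$ contains a point $o'$ all of whose
neighborhoods meet $A_1$ in positive measure.  Apply Theorem \ref{charts} at $o$ with
the foliations exchanged.  Choose $X'$ and $Y'$ to contain the two plaques of $U$ through
$o$, and $Y'$ also to contain a lift of $o'$.  We get a product chart on $O\times Y'$,
where $O$ is connected and has full measure in $X'$.  Its image is open and contains
$o'$, so it lies in $\mathcal O$.  It also contains almost all of $U$.  Thus
$\overline{\mathcal O}$ is open, and $\mathcal O$ has full measure in it.  As $M$ is
connected, $\mathcal O$ has full measure in $M$, contradicting $\mu_0(A_0)>0$.
\end{proof}

\begin{lemma}\label{interp}
For $p>1$ and $\ep>0$ we have
$\int_MP^p\,d\mu_0\leq\ep\int_MS^p\,d\mu_0+C_{p,\ep}$.
\end{lemma}

\begin{proof}
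Let $\varpi(r)$ be the supremum, over all times and all coordinate balls of radius at
most $r$ in a fixed finite adapted atlas, of the mean oscillation of $u$.  Then
$\varpi(r)\to0$ as $r\to0$.  Otherwise, by dilating the coordinates and using Proposition
\ref{C0}, we obtain as above a nonconstant bounded limit on $\C^k\times\C^l$ which is
plurisubharmonic in $z$ and plurisuperharmonic in $w$.  This contradicts the Liouville
theorem on the slices.

Let $\eta_r$ be a radial mollifier at scale $r$.  Then $u-u*\eta_r=K_r*\Delta u$, where
$\Delta$ is the Euclidean Laplacian, $K_r$ is supported in the ball of radius $r$, and
$|DK_r(x)|\leq C|x|^{1-2n}$.  As $|\Delta u|\leq CS$, this gives
\begin{align*}
|Du|\leq Cr^{-1}\varpi(r)+Cr\mathcal M,
\end{align*}
where $\mathcal M$ is the Hardy-Littlewood maximal function of $S$.  At each point take
$r=\ep(\mathcal M+C_\ep)^{-1/2}$, with $C_\ep$ so large that $\varpi(r)\leq\ep^2$.  Then
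$|Du|^2\leq C\ep^2(\mathcal M+C_\ep)$.  The maximal theorem in $L^p$ finishes the proof,
after renaming $\ep$.
\end{proof}

\subsection{Construction of the Barrier}

The next proposition supplies the function which replaces $-u$ in Yau's estimate.
Legendre transforms of families of plurisubharmonic functions go back to Kiselman
\cite{Kis}, and were applied to envelopes by Ross and Witt Nystr\"om \cite{RWN}.

\begin{prop}\label{barrier}
There is a constant $C$ with the following property.  For each $\delta>0$ there is a
function $\Psi$ on $M\times[0,T)$, Lipschitz in $t$ and of class $W^{1,2}(M)$ for each
$t$, such that $0\leq\Psi\leq C$, $|\del_t\Psi|\leq C_\delta$, and for all
$h\in W^{1,2}\cap L^\infty(M)$
\begin{align}
\int_Mh^2\,\LL\Psi\,d\mu&\geq\int_MVh^2\,d\mu-\delta\,\DD(h)-C_\delta\|h\|^2,
\label{B1}\\
\int_Mh^2\,|\N\Psi|^2\,d\mu&\leq C\,\DD(h)+C_\delta\|h\|^2.\label{B2}
\end{align}
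\end{prop}

\begin{proof}
By Proposition \ref{C0} we can fix $\ep\in(0,\frac14]$ with $4\ep\osc u\leq\frac18$ at
all times.  Given $o\in M$, take the chart $\Omega_+\times\Omega_-$ and the functions
$\rho_\pm$ of Corollary \ref{cutoffs}, and pull everything back to this chart.  Its
multiplicity over $M$ is bounded.  Let $\gw_+^w$ and $\hw_+^w$ be the restrictions of
$\gw^u$ and $\hw$ to $\Omega_+\times\{w\}$.  Put
\begin{align*}
\sigma=\ep\,\hw_+^{y_0},\qquad\varrho=\max(\rho_+,0).
\end{align*}
These objects live on $\Omega_+$ and depend on neither $w$ nor $t$.

\smallskip
\emph{Step 1: the envelopes.}  Let $\mathcal A(w,t)$ be the set of pairs
$(\psi,\eta)\in C^\infty(\Omega_+)\times[0,1]$ such that
\begin{align*}
\psi\leq\eta\varrho,\qquad\gw_+^w+\dd\psi\geq\eta\sigma.
\end{align*}
It contains $(0,0)$.  For $\nu\in(0,1)$ and $s>0$ define
\begin{align*}
\EE_\nu(z,w,t)=\sup_{\mathcal A(w,t)}\big(\psi(z)-\nu\eta\big),\qquad
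b_s(z,w,t)=\sup_{\mathcal A(w,t),\ \eta>s}\left(\frac{\psi(z)-s}\eta\right)^+,
\end{align*}
where an empty supremum is $0$.  Then $0\leq\EE_\nu\leq1$ and $0\leq b_s\leq\varrho$.
Also $b_s>\nu$ if and only if $\EE_\nu>s$.  Let $\ell\geq1$ be a large parameter, let
$s_1=\frac14e^{-\ell}$ and $s_2=\frac14$, and set
\begin{align}\label{betadef}
\beta_+=\frac1\ell\int_{s_1}^{s_2}b_s^2\,\frac{ds}s
=\int_0^12\nu\,\vartheta(\EE_\nu)\,d\nu,\qquad
\vartheta(x)=\frac1\ell\int_{s_1}^{s_2}\mathbf 1_{\{s<x\}}\frac{ds}s.
\end{align}
The two expressions agree by Fubini's theorem.  We use the first along $T_+$ and the
second along $T_-$.  Note that $0\leq\beta_+\leq1$ and
\begin{align}\label{thetaprime}
0\leq\vartheta'(x)\leq\frac2{\ell\,(x+s_1)}.
\end{align}

If $w$ is so close to $y_0$ that $\hw_+^w\geq\frac12\hw_+^{y_0}$, then
$\psi=\rho_++4\ep(\inf_Mu-u(\cdot,w))$ satisfies
\begin{align*}
\gw_+^w+\dd\psi\geq(1-4\ep)\gw_+^w+4\ep\hw_+^w-\sigma\geq\sigma.
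\end{align*}
So $(\psi,1)\in\mathcal A(w,t)$, and $\psi\geq\frac12$ wherever $\rho_+\geq\frac58$.
Hence $\beta_+\geq\frac1{16}$ on a neighborhood of $(x_0,y_0)$ which is independent of
$t$ and $\ell$.

Let $(\psi,\eta)\in\mathcal A(w,t)$.  By (\ref{udot}), subtracting
$u(\cdot,w,t')-u(\cdot,w,t)+C|t-t'|$ from $\psi$ gives an element of $\mathcal A(w,t')$.
Thus $\EE_\nu$ is uniformly Lipschitz in $t$, and $|\del_t\beta_+|\leq C_\ell$.  Also
\begin{align}\label{scaling}
(a\psi,a\eta)\in\mathcal A(w',t)\qquad\text{if }0\leq a\leq1\text{ and }
a\gw_+^w\leq\gw_+^{w'}.
\end{align}
So for fixed $t$ the functions $\EE_\nu$ and $\beta_+$ are locally Lipschitz in $w$,
uniformly in $z$ and $\nu$.  We now fix $t$ and omit it.

\smallskip
\emph{Step 2: two differential inequalities.}  We claim that, in the sense of
distributions on each slice,
\begin{align}\label{twoineq}
\Delta_+\beta_+\geq2(\tr_{g_+}\sigma)\,\beta_+-\frac{2k}{s_1},\qquad
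\Delta_-\EE_\nu\leq l.
\end{align}
For a pair with $\eta>s$, the function $v=(\psi-s)/\eta$ satisfies $v\leq1$ and
$\Delta_+v\geq\tr_{g_+}\sigma-k/s$.  Hence
$\Delta_+(v^+)^2\geq2(\tr_{g_+}\sigma)(v^+)^2-2k/s$.  This linear inequality is preserved
by finite maxima and by bounded increasing limits.  A supremum of continuous functions
is the supremum of countably many of them, so the inequality holds for $b_s^2$.
Averaging in $s$ gives the first claim.

For the second, take a small coordinate disc $\lambda\mapsto w+\lambda\xi$,
$|\lambda|\leq1$, in $\Omega_-$.  By (\ref{pc}) and Jensen's formula,
\begin{align}\label{jensen}
\frac1{2\pi}\int_0^{2\pi}\gw_+^{w+e^{i\alpha}\xi}\,d\alpha=\gw_+^w-\dd q,\qquad
q(z)=\frac2\pi\int_D\log\frac1{|\lambda|}\;g_-(\xi,\bar\xi)(z,w+\lambda\xi)\,dA.
\end{align}
The function $q$ is smooth on all of $\Omega_+$, and $q\geq0$.  Fix $z$.  At each point of
the boundary circle choose a pair which nearly attains $\EE_\nu(z,\cdot)$.  By
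(\ref{scaling}) and compactness we can make the choice piecewise constant, with
arbitrarily small loss.  Let $(\bar\psi,\bar\eta)$ be the average of these pairs.  By
(\ref{jensen}) and $q\geq0$, the pair $(\bar\psi-q,\bar\eta)$ belongs to $\mathcal A(w)$.
Therefore
\begin{align*}
\frac1{2\pi}\int_0^{2\pi}\EE_\nu(z,w+e^{i\alpha}\xi)\,d\alpha\leq\EE_\nu(z,w)+q(z).
\end{align*}
This says that $\EE_\nu(z,\cdot)$ minus a local K\"ahler potential of $g_-(z,\cdot)$ is
plurisuperharmonic, and the second claim follows.  A bounded function whose Laplacian is
bounded below has locally finite energy.  With Step 1 this shows
$\beta_+\in W^{1,2}_{\mathrm{loc}}(\Omega_+\times\Omega_-)$.

\smallskip
\emph{Step 3: energy bounds.}  Fix a compactly supported cutoff $\zeta$ on the chart,
equal to $1$ near the closure of $\{\rho_+>0\}\times\{\rho_->0\}$.  Then
$|\N\zeta|^2\leq CV$.  Test the first inequality in (\ref{twoineq}) with
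$\beta_+\zeta^2h^2$.  By (\ref{ibp}) and Cauchy-Schwarz,
\begin{align}\label{along}
\int\zeta^2h^2|\N_+\beta_+|^2\,d\mu\leq C\,\DD(h)+C_\ell\|h\|^2.
\end{align}
Next, $v_\nu=\log(\EE_\nu+s_1)$ satisfies $\Delta_-v_\nu\leq l/s_1-|\N_-v_\nu|^2$.
Testing with $\zeta^2h^2$ gives
\begin{align*}
\int\zeta^2h^2|\N_-v_\nu|^2\,d\mu\leq C\,\DD(h)+C_\ell\|h\|^2.
\end{align*}
In both estimates the coefficient of $\DD(h)$ is independent of $\ell$.  By
(\ref{betadef}) and (\ref{thetaprime}) we have
$|\N_-\beta_+|^2\leq4\ell^{-2}\int_0^12\nu|\N_-v_\nu|^2d\nu$, and so
\begin{align}\label{across}
\int\zeta^2h^2|\N_-\beta_+|^2\,d\mu\leq\frac C{\ell^2}\,\DD(h)+C_\ell\|h\|^2.
\end{align}

\smallskip
\emph{Step 4: conclusion.}  Define $\beta_-$ in the same way with the foliations
exchanged, and put $\beta=\beta_+\beta_-$.  This function has compact support in the
chart, and $\beta\geq\frac1{256}$ on a fixed neighborhood of $(x_0,y_0)$.  By (\ref{ibp}),
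\begin{align*}
\int h^2\Delta_+\beta\,d\mu=\int\zeta^2\beta_-h^2\,\Delta_+\beta_+\,d\mu
+\int\IP{\N_+\beta_-,\;h^2\,\N_+\beta_+-\beta_+\left(\N h^2+h^2\Gamma\right)}d\mu.
\end{align*}
The last integrand is supported where $\zeta=1$.  By (\ref{along}) and the analogue of
(\ref{across}) for $\N_+\beta_-$, its integral is at most
$C\ell^{-1}\DD(h)+C_\ell\|h\|^2$ in absolute value.  Apply (\ref{twoineq}) to the first
term on the right, and add the corresponding estimate for $\Delta_-\beta$.  Since
$\sigma\geq c\,\hw_+^w$ throughout the chart, and likewise for $T_-$, we obtain
\begin{align*}
\int h^2\,\LL\beta\,d\mu\geq c\int\beta\,Vh^2\,d\mu-\frac C\ell\,\DD(h)-C_\ell\|h\|^2.
\end{align*}
By (\ref{along}), (\ref{across}) and their analogues, $\beta$ also satisfies (\ref{B2}),
with $C_\ell$ in place of $C_\delta$.

Push $\beta$ forward to $M$ by summing over preimages.  Choose finitely many points $o$
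whose fixed neighborhoods cover $M$, and add the resulting functions.  The sum is
everywhere at least $\frac1{256}$.  Let $\Psi$ be a large fixed multiple of it, and then
choose $\ell$ large in terms of $\delta$.
\end{proof}

\subsection{Second Order Estimate}

The barrier absorbs the terms involving $V$.  To control the region where the metric is
large we combine $S$ with the gradient, and then use Lemma \ref{interp}.  This is an
integral form of the method of Hou, Ma and Wu \cite{HMW} and of Dinew and Ko\l odziej
\cite{DK}.

\begin{prop}\label{Lp}
For every $p\geq2$ and $t<T$ we have $\int_MS^p\,d\mu_0\leq C_p$.
\end{prop}

\begin{proof}
We will choose constants $K,\delta,N$, in this order.  With $G$ and $\theta$ as in
Proposition \ref{evol} and $\Psi$ as in Proposition \ref{barrier}, let
\begin{align*}
Q=\log G-\frac1p\phi_++K\left(\Psi+\dot u^2\right),\qquad h=e^{pQ/2},\qquad I=\|h\|^2.
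\end{align*}
The term $\phi_+/p$ is there to cancel the density of $\mu$:
\begin{align}\label{density}
G^p\,d\mu_0\leq h^2\,d\mu\leq e^{CpK}G^p\,d\mu_0.
\end{align}
The function $I$ is locally Lipschitz in $t$, and $\del_t\phi_+=\Delta_+\dot u$.  For
almost every $t$,
\begin{align*}
I'=p\int h^2\heat Q\,d\mu+p\int h^2\LL Q\,d\mu+\int h^2\Delta_+\dot u\,d\mu.
\end{align*}
By (\ref{ibp}), the last two terms add up to
\begin{align*}
-\int\left(4|\N h|^2+2h\IP{\N h,\Gamma}+\IP{\N_+\dot u,2h\N h+h^2\Gamma}\right)d\mu
\leq\int\left(-3|\N h|^2+C\VV h^2\right)d\mu.
\end{align*}
For the first term we use (\ref{phiev}), (\ref{Gev}), Proposition \ref{barrier} and
$\heat\dot u^2=-2|\N\dot u|^2$.  Altogether, for a constant $C_0$ independent of
$p,K,\delta,N$,
\begin{align*}
I'\leq&\ \int\left(-3|\N h|^2+p(C_0-K)\VV h^2-c|\N\phi_+|^2h^2\right)d\mu
+pK\delta\,\DD(h)+p(C+KC_\delta)I\\
&\ +\int\left(-\frac{pN}2(1-\theta)+2p\sqrt{N\theta}\,|\N\log G|\right)h^2\,d\mu.
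\end{align*}
Take $K=C_0+3$ and $\delta=1/(pK)$.  The first line on the right is then at most
\begin{align*}
-2\DD(h)-c\int|\N\phi_+|^2h^2\,d\mu+C_pI.
\end{align*}
On the other hand, by the definition of $Q$, (\ref{udot}) and (\ref{B2}),
\begin{align*}
\int|\N\log G|^2h^2\,d\mu\leq C_p\left(\DD(h)+\int|\N\phi_+|^2h^2\,d\mu+I\right).
\end{align*}
So we can absorb the term containing $|\N\log G|$ by Cauchy-Schwarz, which leaves
\begin{align*}
I'\leq\left(C_p-\frac{pN}2\right)I+C_pN\int\theta h^2\,d\mu.
\end{align*}
Here $C_p$ does not depend on $N$.  Fix $N=N(p)$ so that the coefficient of $I$ is at most
$-3$.  Since $\theta G^p=NPG^{p-1}$, we may apply (\ref{density}), Young's inequality and
Lemma \ref{interp} in turn to get
\begin{align*}
I'\leq-3I+C_p\int PG^{p-1}\,d\mu_0\leq-2I+C_p\int P^p\,d\mu_0\leq-I+C_p.
\end{align*}
Thus $I\leq C_p$ on $[0,T)$, and the result follows from (\ref{density}).
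\end{proof}

\begin{thm}\label{C2}
On $M\times[0,T)$ we have $S\leq C$.  In particular $C^{-1}\hg\leq g\leq C\hg$ and
$|\del\delb u|_{\hg}\leq C$.
\end{thm}

\begin{proof}
We use the Krylov-Tso maximum principle \cite[Theorem 7.1]{Lieb}.  It states that if
$v\leq0$ on the parabolic boundary of a cylinder of bounded size in
$\mathbb R^d\times\mathbb R$, and $\del_tv-a^{ij}v_{ij}\leq\psi$ with $(a^{ij})>0$, then
\begin{align*}
\sup v\leq C_d\,\big\|\psi^+(\det a)^{-1/(d+1)}\big\|_{L^{d+1}}.
\end{align*}
For $\LL$ we have $d=2n$ and $\det a\geq cS^{-2n}$.  Take a coordinate cylinder of height
at most $1$, and a cutoff $\zeta$ with bounded derivatives which vanishes on its
parabolic boundary, except possibly at $t=0$.  By (\ref{Sev}), $V\leq S$ and
Cauchy-Schwarz,
\begin{align*}
\heat(\zeta^2S)\leq CS^2+4|\N\zeta|^2S+S\heat\zeta^2\leq CS^2.
\end{align*}
Since $S=2n$ at $t=0$, we conclude that $\sup\zeta^2S\leq2n+C\|S^3\|_{L^{2n+1}}$.  This is
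bounded by Proposition \ref{Lp}.
\end{proof}

\section{Existence and Convergence}\label{proofsec}

We need the following consequence of the Evans-Krylov estimate of Streets and Warren.

\begin{thm}[{\cite[Corollary 4.4]{SW}}]\label{rigidity}
Let $U$ be a smooth solution of
$\del_tU=\log\det U_{z\bar z}-\log\det(-U_{w\bar w})$ on $\C^n\times(-\infty,0]$.  Suppose
that $\del\delb U$ is bounded and that $U_{z\bar z}$ and $-U_{w\bar w}$ are uniformly
positive.  Then $\del\delb U$ is constant in space.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that the spatial derivative of $\del\delb u$ is bounded on $M\times[0,T)$.
If not, there are points $(x_j,t_j)$ at which its $\hg$-norm attains its maximum
$m_j\to\infty$ over $M\times[0,t_j]$.  Take the local potential $U$ of (\ref{localeq}) below,
and let $U_j(x,t)=m_j^2U(x_j+m_j^{-1}x,t_j+m_j^{-2}t)$.  By Theorem \ref{C2} and the choice
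of $m_j$, the matrices $H_j=\del\delb U_j$ and their spatial gradients are bounded.
Differentiating (\ref{localeq}) twice shows that each entry of $H_j$ solves a uniformly
parabolic equation with bounded right hand side.  The Krylov-Safonov, $L^p$ and Schauder
estimates then bound all derivatives of $H_j$ locally.

A subsequence converges smoothly to a family $H$ of closed forms on
$\C^n\times(-\infty,0]$.  It satisfies $\del_tH=\del\delb\psi$, where
$\psi=\log\det H_{z\bar z}-\log\det(-H_{w\bar w})$.  Choose a potential for $H$ at time
$0$, and extend it in time by integrating $\psi$.  This produces a solution as in Theorem
\ref{rigidity} whose complex Hessian has nonzero gradient at $(0,0)$, a contradiction.

The same linear estimates, without rescaling, now bound all derivatives of $g$ uniformly
in time.  With Proposition \ref{C0} they bound all spatial derivatives of $u$.  Hence
$T=\infty$.

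For the convergence we follow Cao \cite{Cao}.  By (\ref{udot}) and the Harnack inequality
on unit time intervals, $\osc_M\dot u\leq Ce^{-at}$ for some $a>0$.  Since $\sup_M\dot u$
decreases and $\inf_M\dot u$ increases, there is a real number $c$ with
$|\dot u-c|\leq Ce^{-at}$.  So $u-ct$ converges exponentially in $C^0$, and by
interpolation in $C^\infty$.  The limit is admissible by Theorem \ref{C2}, and solves
(\ref{elliptic}).

Finally let $(u,c)$ and $(u',c')$ be two admissible solutions.  Admissible functions form
a convex set, so $\LL'(u-u')=c-c'$ for an elliptic operator $\LL'$ without zeroth order
term.  Evaluating at the extrema of $u-u'$ gives $c=c'$.  By the strong maximum principle
$u-u'$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
A representative of $\chi$ has the form $\rho_B^{1,1}(\hg)-\square F$.  By
(\ref{transgression}),
\begin{align*}
\rho_B^{1,1}(g^u)=\rho_B^{1,1}(\hg)-\square(\phi_+-\phi_-).
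\end{align*}
If $\square v=0$, both partial Laplacians of $v$ vanish, so $v$ is constant.  The first
claim is therefore equivalent to the unique solvability of (\ref{elliptic}).  If $\chi=0$,
choose $F$ with $\rho_B^{1,1}(\hg)=\square F$.  The solution of (\ref{parabolic}) then
satisfies $\del_t\gw^u=-\rho_B^{1,1}(g^u)$, and the second claim follows from Theorem
\ref{main}.
\end{proof}

\section{Appendix: Evolution Equations}\label{calcsec}

We prove Proposition \ref{evol}.  Locally $\hw=\square\hat U$ for a smooth function
$\hat U$ \cite{GHR}.  Thus $U=\hat U+u$ satisfies $g_+=U_{z\bar z}$, $g_-=-U_{w\bar w}$ and
\begin{align}\label{localeq}
\del_tU=\log\det U_{z\bar z}-\log\det(-U_{w\bar w})+\Phi,
\end{align}
where $\Phi$ is a fixed smooth function.  Sums of squares of components below refer to an
adapted $g$-unitary basis at the point considered.

\begin{proof}[Proof of (\ref{phiev})]
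Let $\Theta=\sum|U_{z_iw_p\bar w_q}|^2+\sum|U_{w_pz_i\bar z_j}|^2$.  Since
$\del_t\log\det g_+=\Delta_+\del_tU$,
\begin{align*}
\heat\log\det g_+=-\Delta_+\log\det g_--\Delta_-\log\det g_++\Delta_+\Phi
=\Theta+\Delta_+\Phi.
\end{align*}
The fourth order terms cancel by (\ref{pc}).  Hence $\heat\phi_+\geq\Theta-CV$.  Also
$|\N_-\phi_+|^2+|\N_+\phi_-|^2\leq C(\Theta+V)$.  As $\phi_+=\phi_-+\dot u+F$, we get
$|\N\phi_+|^2\leq C(\Theta+\VV)$, and (\ref{phiev}) follows.
\end{proof}

The next computation concerns the partially Legendre transformed Hessian $W$ of
\cite{SW}.  The exact form (\ref{Wev}) of its evolution is a case of the
Hermitian-Yang-Mills description of pluriclosed flow in \cite{S2,GJS}.  We include a short
derivation which allows for the term $\Phi$.

\begin{proof}[Proof of (\ref{Sev})]
For $e=(\xi,\alpha)\in\C^k\times\C^l$ define the Hermitian form
\begin{align*}
W(e,e)=\max\left\{U_{v\bar v}-2\Real\sum\alpha_q\overline{\eta^q}\ :\
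v=(\xi,\eta),\ \eta\in\C^l\right\}.
\end{align*}
The maximizer is determined by $U_{v\bar w_q}=\alpha_q$.  The map $e\mapsto v$ is a linear
isomorphism, and $W(e,e)=|v|_g^2$.  For constant $e,e'$ with maximizers $v,v'$, any first
derivative $\del_a$ satisfies
\begin{align*}
\del_aW(e,e')=U_{v\bar v'a},\qquad(g_-)_{p\bar q}\,\del_a\eta^p=U_{v\bar w_qa}.
\end{align*}
Let $b$ run over all the $z_i$ and $w_p$.  Differentiating once more, and differentiating
(\ref{localeq}) twice, we find
\begin{align*}
\LL W(e,e)&=\sum U_{v\bar vb\bar b}+\sum|U_{v\bar w_qb}|^2+\sum|U_{v\bar w_q\bar b}|^2,\\
\del_tW(e,e)&=\sum U_{v\bar vb\bar b}-\sum|U_{vz_i\bar z_j}|^2
+\sum|U_{vw_p\bar w_q}|^2+\Phi_{v\bar v}.
\end{align*}
Now let $a$ run over the $z_i$ and the $\bar w_p$.  Subtracting,
\begin{align}\label{Wev}
\heat W(e,e)=\Phi_{v\bar v}-\sum_{a,b}|U_{v\bar ba}|^2
=\Phi_{v\bar v}-\sum_a\big|(\del_aW)(e,\cdot)\big|_W^2.
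\end{align}
If $e$ is instead a time-independent holomorphic function of $(z,\bar w)$, the product rule
gives the same formula with $(\del_aW)(e,\cdot)+W(\del_ae,\cdot)$ in place of
$(\del_aW)(e,\cdot)$.  The value of this functional on $e$ is $\del_a[W(e,e)]$.  Also
$\Phi_{v\bar v}\leq C|v|_{\hg}^2\leq CV\,W(e,e)$.  So $\psi=W(e,e)$ satisfies
\begin{align}\label{logsub}
\heat\psi\leq-\psi^{-1}|\N\psi|^2+CV\psi.
\end{align}
By Cauchy-Schwarz, this inequality is preserved under sums.

Let $\hat W$ be the form defined by $\hat U$.  At a given point choose a frame which is
holomorphic in $(z,\bar w)$ and $\hat W$-unitary up to second order terms.  Those terms
contribute at most $CV\tr_{\hat W}W$ to $\heat\tr_{\hat W}W$, so $\tr_{\hat W}W$ satisfies
(\ref{logsub}).  Evaluating the trace on vectors of the forms $(\xi,\hat U_{\xi\bar w})$
and $(0,\alpha)$ gives
\begin{align*}
\tr_{\hat W}W=\tr_{\hg_+}g_++\tr_{g_-}\hg_-
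+\hg_+^{i\bar j}g_-^{p\bar q}u_{z_i\bar w_q}u_{w_p\bar z_j}.
\end{align*}
By (\ref{Sblocks}), $S$ is the sum of this quantity and the one obtained by exchanging the
foliations.
\end{proof}

\begin{proof}[Proof of (\ref{Gev})]
Differentiating (\ref{parabolic}) once in fixed coordinates gives $\heat u_b=O(1+V)$.  At a
given point choose a holomorphic frame of $T^{1,0}M$ which is $\hg$-unitary up to second
order terms, and let $s_\alpha$ be the components of $\del u$ in this frame.  They are
combinations of the $u_b$ with holomorphic coefficients, so at the point
\begin{align*}
\sum|\N\bar s_\alpha|^2=S-2n,\qquad\heat s_\alpha=O\big(1+V+\sqrt{VS}\big).
\end{align*}
It follows that
\begin{align*}
\heat P\leq-\sum|\N s_\alpha|^2-\tfrac12S+C(1+V)P.
\end{align*}
As in B\l ocki's gradient estimate \cite{Bl2}, we separate the two halves of $\N P$.  Put
$\Xi=\sum s_\alpha\N\bar s_\alpha$.  Then $|\Xi|^2\leq PS$ and
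$|\N P-\Xi|^2\leq P\sum|\N s_\alpha|^2$.  With (\ref{Sev}) and Cauchy-Schwarz this gives
\begin{align*}
\heat G\leq-G^{-1}|\N G-N\Xi|^2-\tfrac N2S+C(1+V)G.
\end{align*}
Therefore
\begin{align*}
\heat\log G\leq C(1+V)-\frac{NS}{2G}+\frac{2N|\Xi|}G\,|\N\log G|.
\end{align*}
Since $S/G=1-\theta$ and $N|\Xi|/G\leq\sqrt{N\theta}$, this is (\ref{Gev}).
\end{proof}

\end{document}
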